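\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\sF}{\mathscr F}
\newcommand{\sE}{\mathscr E}
\newcommand{\sO}{\mathscr O}
\newcommand{\g}{\mathfrak g}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\BK}{\overline{\mathcal{BK}}}
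\setlist[enumerate,1]{label={\rm(\arabic*)},ref={\rm\arabic*}}

\title{Foliations on hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32M25, 53C26 (primary); 14D07, 14J42, 32Q25 (secondary)}
\keywords{Hyperk\"ahler manifold, singular foliation, Lagrangian fibration, torus quotient, Ricci-flat metric, monodromy}

\begin{document}

\begin{abstract}
We classify the singular holomorphic foliations of every rank on non-projective compact hyperk\"ahler manifolds. On projective ones, we classify those whose canonical bundle is not big. Such a foliation is either a linear Lagrangian foliation of a torus quotient, or is built from a Lagrangian fibration in one of three explicit ways. This extends Brunella's theorem on K3 surfaces to all dimensions and all deformation types. The proof combines the recent solution of the SYZ conjecture with degenerations of Ricci-flat metrics and the Ax--Schanuel theorem.
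\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A singular holomorphic foliation on a complex manifold is a saturated subsheaf $\sF$ of the tangent sheaf which is closed under the Lie bracket. Its basic invariant is the canonical bundle $K_\sF=(\det\sF)^\vee$. On a projective manifold every rational vector field defines a foliation, so a classification can only be expected when $K_\sF$ is small. On a non-algebraic manifold, one may hope to list all foliations.

Brunella did this for non-projective K\"ahler surfaces \cite[Section~10]{Bru02}. A foliation on a non-projective K3 surface comes from a linear foliation of a torus, or is an elliptic fibration, or is turbulent with respect to one. In higher dimensions, he treated foliations of codimension one on complex tori \cite{Bru10}. There is also a structure theory for foliations with numerically trivial canonical bundle on projective manifolds; see \cite{LPT18}. It says nothing about irreducible symplectic manifolds, the higher-dimensional analogues of K3 surfaces, because their tangent bundles are stable and so $K_\sF$ is never numerically trivial. To our knowledge, the classification problem on these manifolds has been open in every dimension greater than two.

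We solve it here, with no condition on the rank, the singularities, or the second Betti number. The four types in the following statement are described in Definition~\ref{def types}.

\begin{theorem}\label{thm intro}
Let $X$ be a non-projective irreducible symplectic manifold, and let $\sF$ be a foliation on $X$ with $0<\operatorname{rk}\sF<\dim X$. Then one of the following holds:
\begin{enumerate}
\item The manifold $X$ is bimeromorphic to a finite quotient of a complex torus, and $\sF$ is induced by a linear Lagrangian foliation of that torus.
\item There is a Lagrangian fibration $f\colon X\to B$, and $\sF$ is tangent to the fibers and linear on the general one.
\item There is a Lagrangian fibration $f\colon X\to B$, and $\sF$ is the pullback of a foliation on $B$.
\item There is an isotrivial Lagrangian fibration $f\colon X\to B$, and $\sF$ is turbulent with respect to $f$.
\end{enumerate}
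\end{theorem}

The same list answers the corresponding question on projective manifolds. Both results are contained in Theorem~\ref{thm main}.

\begin{theorem}\label{thm intro projective}
Let $X$ be a projective irreducible symplectic manifold of dimension $2n$, and let $\sF$ be a foliation on $X$ with $0<\operatorname{rk}\sF<2n$. Then $K_\sF$ has Iitaka dimension $0$, $n$, or $2n$. It fails to be big if and only if $\sF$ is of one of the four types above on some irreducible symplectic manifold birational to $X$.
\end{theorem}

Here $K_\sF$ is computed on $X$ itself. We make no claim about foliations whose canonical bundle is big on $X$ and ceases to be big after blowing up.

The Lagrangian fibrations are supplied by the hyperk\"ahler SYZ conjecture, which was proved in the recent preprint \cite{OAI26}; see also Engel--Mauri \cite{EM26}. We use it only through Lemma~\ref{lem syz}. For the known deformation types it had been established earlier; see the references in \cite[Section~2.4]{KL25}.

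\subsection{Outline of the argument}

Like Brunella, we start from the Zariski decomposition $K_\sF=P+N$. If $K_\sF$ is not big, then $P$ is either zero or a non-zero isotropic class for the Beauville--Bogomolov--Fujiki form. The following example shows what to expect when $P=0$.

\begin{example}
Let $S$ be the Kummer surface of a two-dimensional torus $T$, and let $\sF$ be induced by a constant vector field on $T$. Then $2K_\sF$ is the sum of the sixteen exceptional curves. As the areas of these curves tend to zero, the Ricci-flat metrics of $S$ converge to a flat metric on $T/\pm1$. The degree of $\sF$ tends to zero as well, and $\sF$ is parallel in the limit.
\end{example}

In general, we shrink the components of $N$ and find that $\sF$ is parallel for the limit metric. As $h^{2,0}(X)=1$, this forces $\sF$ to be Lagrangian and the metric to be flat. If the components of $N$ could be contracted, the decomposition theorem \cite{BGL22} would now produce a torus. However, the contraction results of \cite{BL21} for non-projective manifolds need a lower bound on the second Betti number of the contracted variety, and this bound fails in examples that do occur (Example~\ref{ex order three}). We therefore work with the metric limit. Its singular set has real codimension four, so almost every flat plane avoids it. This makes the developing map injective, and Bieberbach's theorem gives the torus.

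If $P\neq0$, it defines a Lagrangian fibration, and $\sF$ has degree zero on the fibers. Suppose that $\sF$ is neither tangent to the fibers nor a pullback. Integrability then yields curves in the base along which some holomorphic $1$-form on the fibers has constant periods. For a non-isotrivial fibration, we show that the algebraic monodromy group is a product of symplectic groups. These curves are then atypical intersections, and the Ax--Schanuel theorem rules them out. The use of functional transcendence for Lagrangian fibrations is due to Bakker \cite{Bak22}, who built on work of van Geemen--Voisin \cite{vGV16}.

\subsection{Organization of the article}

Section~\ref{sec symplectic} collects known results on cones and Lagrangian fibrations, and Section~\ref{sec foliations} introduces the four types of foliations. The two main tools are developed in Sections~\ref{sec flat} and~\ref{sec monodromy}, which are independent of each other. The classification is proved in Section~\ref{sec classification}. In Section~\ref{sec examples}, we count the foliations on manifolds without meromorphic functions and give examples.

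\subsection*{Conventions}
We write $\kappa(L)$ for the Iitaka dimension of a line bundle $L$ and $\rho(X)$ for the rank of the N\'eron--Severi group $\NS(X)$. A real $(1,1)$-class is \emph{nef} if it is a limit of K\"ahler classes, and \emph{pseudoeffective} if it contains a closed positive current.

\section{Irreducible symplectic manifolds}\label{sec symplectic}

Throughout, $X$ is an \emph{irreducible symplectic manifold} of dimension $2n$, that is, a simply connected compact K\"ahler manifold such that $H^0(X,\Omega_X^2)$ is spanned by a symplectic form $\sigma$. A \emph{model} of $X$ is an irreducible symplectic manifold together with a bimeromorphic map to $X$. Such a map is an isomorphism in codimension one and induces an isometry of the Beauville--Bogomolov--Fujiki forms $q$. We use it to identify classes, line bundles, and saturated subsheaves of the tangent sheaves.

The form $q$ has signature $(1,b_2(X)-3)$ on $H^{1,1}(X,\R)$. The Fujiki relation gives constants $c,c'>0$ with
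\begin{equation}\label{eq fujiki}
\int_X\beta\,\alpha^{2n-1}=c\,q(\beta,\alpha)\,q(\alpha)^{n-1},\qquad
\int_X\beta\,\ell^{n}\alpha^{n-1}=c'\,q(\beta,\ell)\,q(\alpha,\ell)^{n-1}
\end{equation}
for all $\alpha,\beta,\ell\in H^2(X,\R)$ with $q(\ell)=0$. By Huybrechts' projectivity criterion \cite{Huy99}, $X$ is non-projective exactly when $q$ is negative semidefinite on $\NS(X)$.

\subsection{Cones and Zariski decompositions}

The \emph{positive cone} is the component of $\{q>0\}\subset H^{1,1}(X,\R)$ which contains the K\"ahler classes. Let $\BK$ be the closure of the union of the K\"ahler cones of all models. We need the following results from \cite{Huy03} and \cite[Section~4]{Bou04}.

\begin{theorem}[Huybrechts, Boucksom]\label{thm cones}\leavevmode
\begin{enumerate}
\item\label{cones nef} A class $\alpha$ in the closure of the positive cone is nef if it is non-negative on all rational curves. It lies in $\BK$ if and only if $q(\alpha,D)\geq0$ for all prime divisors $D$. Distinct prime divisors $D,D'$ satisfy $q(D,D')\geq0$.
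\item\label{cones dual} The pseudoeffective cone and $\BK$ are dual with respect to $q$.
\item\label{cones zariski} A pseudoeffective line bundle $L$ decomposes as $L=P+N$, where $P\in\BK$ is rational, $N$ is an effective $\Q$-divisor whose components have negative definite Gram matrix, and $P$ is orthogonal to these components. Every effective divisor in $|mL|$ contains $mN$. In particular, $\kappa(L)=\kappa(P)$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem model}
A class $\alpha\in\BK$ is nef on some model of $X$ in each of the following cases:
\begin{enumerate}
\item\label{model proj} $X$ is projective, and $\alpha$ is the class of an effective $\Q$-divisor.
\item\label{model big} $b_2(X)\geq5$ and $q(\alpha)>0$.
\end{enumerate}
Moreover, a class in the closure of the positive cone which is orthogonal to $\NS(X)$ is nef on $X$.
\end{lemma}

\begin{proof}
Case~\eqref{model proj} follows from the termination of flops proved in \cite{MZ13}. By \cite{AV15}, the K\"ahler cones of the models are chambers of an arrangement of hyperplanes in the positive cone. If $b_2(X)\geq5$, these hyperplanes are orthogonal to integral classes of bounded negative square \cite{AV20}, so the arrangement is locally finite. This gives~\eqref{model big}. Finally, the class of a curve is $q$-dual to an element of $\NS(X)_\Q$. Hence the last claim follows from Theorem~\ref{thm cones}\eqref{cones nef}.
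\end{proof}

\subsection{Lagrangian fibrations}\label{sec fibrations}

A \emph{Lagrangian fibration} is a surjective morphism $f\colon X\to B$ with connected fibers onto a normal projective variety with $0<\dim B<2n$. By Matsushita's theorem, $\dim B=n$ and the smooth fibers are Lagrangian abelian varieties; see \cite[Section~2.3]{KL25} for an account which covers the K\"ahler case.

Let $U\subset B$ be a smooth dense Zariski open set over which $f$ is smooth, and put $A_b=f^{-1}(b)$. Let $\nabla$ be the Gauss--Manin connection of $R^1f_*\C|_U$, and let $\sE$ be the Hodge bundle, with fibers $\sE_b=H^{1,0}(A_b)$. For $a\in T_bU$, the derivative of the period map is a map $\theta(a)\colon H^{1,0}(A_b)\to H^{0,1}(A_b)$. We extend it by zero to an endomorphism of $H^1(A_b,\C)$.

\begin{theorem}\label{thm fibration}
Every Lagrangian fibration has the following properties:
\begin{enumerate}
\item\label{fib inv} The monodromy invariants of $\bigwedge^2H^1(A_b,\R)$ form a line, spanned by a polarization.
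\item\label{fib cubic} Contraction with $\sigma$ gives an isomorphism $\iota\colon T_U\to\sE$, and $\theta(a)\iota(a')=\theta(a')\iota(a)$ for all $a,a'\in T_bU$.
\item\label{fib var} Either $\theta=0$, or $a\mapsto\theta(a)$ is injective at a general point of $U$.
\end{enumerate}
\end{theorem}

\begin{proof}
The restriction $H^2(X,\Q)\to H^2(A_b,\Q)$ has rank one \cite{Mat16}, so~\eqref{fib inv} follows from Deligne's invariant cycle theorem. Item~\eqref{fib cubic} is the cubic condition of Donagi--Markman \cite{DM96}, and~\eqref{fib var} is the main theorem of \cite{Bak22}.
\end{proof}

If $\theta=0$, then $f$ is called \emph{isotrivial}. In this case, it is locally a product over $U$ by the Fischer--Grauert theorem.

\subsection{Isotropic classes}

The SYZ conjecture is now the following theorem.

\begin{theorem}[\cite{OAI26}; see also \cite{EM26}]\label{thm syz}
A nef line bundle $L$ on $X$ with $c_1(L)\neq0$ and $q(L)=0$ is semiample.
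\end{theorem}

A multiple of such an $L$ is the pullback of an ample line bundle under a Lagrangian fibration. We need a version for classes which are not nef. The deformation argument in its proof is taken from \cite[Section~2.4]{KL25}.

\begin{lemma}\label{lem syz}
Let $P\in\BK$ be a non-zero rational class with $q(P)=0$. Then some model of $X$ has a Lagrangian fibration such that $P$ is the pullback of an ample class. In particular, $\kappa(P)=n$. If $X$ is not projective, this model can be taken to be $X$.
\end{lemma}

\begin{proof}
If $X$ is not projective, then $q$ is semidefinite on $\NS(X)$, so $P$ is orthogonal to $\NS(X)$. Hence $P$ is nef by Lemma~\ref{lem model}, and Theorem~\ref{thm syz} applies.

Let $X$ be projective, and let $L$ be a line bundle whose class is a positive multiple of $P$. A very general small deformation $(X_t,L_t)$ of $(X,L)$ has Picard rank one and is thus non-projective. As in the first case, $L_t$ is nef, so a power of $L_t$ has a section. By semicontinuity, so does a power of $L$. Now Lemma~\ref{lem model}\eqref{model proj} makes $P$ nef on a model, where Theorem~\ref{thm syz} applies.
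\end{proof}

\section{Foliations}\label{sec foliations}

\begin{definition}
A \emph{distribution} on $X$ is a saturated coherent subsheaf $\sF\subset T_X$ with $0<\operatorname{rk}\sF<2n$. It is a \emph{foliation} if it is closed under the Lie bracket. We denote by $\Sing\sF$ the analytic set, of codimension at least two, where $\sF$ is not a subbundle.
\end{definition}

A distribution is determined by its restriction to any non-empty open set. We can therefore describe the four types on dense open sets.

\begin{definition}\label{def types}
Let $\sF$ be a foliation on $X$.
\begin{enumerate}
\item Let $T$ be a complex torus, and let $G$ be a finite group of biholomorphisms of $T$ preserving a holomorphic symplectic form and a linear Lagrangian foliation. If $\sF$ corresponds to this foliation under a bimeromorphic map $X\dashrightarrow T/G$, we call $\sF$ a \emph{Kummer foliation}.
\end{enumerate}
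For the other three types, let $f\colon X\to B$ be a Lagrangian fibration.
\begin{enumerate}[resume]
\item We call $\sF$ \emph{vertical linear} if there is a coherent subsheaf $\mathscr V\subset\Omega^1_B$ such that $\sF$ is generically spanned by the vector fields which are $\sigma$-dual to the forms $f^*\beta$ with $\beta\in\mathscr V$.
\item We call $\sF$ a \emph{pullback} if generically $\sF=df^{-1}(\mathscr H)$ for a foliation $\mathscr H$ on $B$.
\item We call $\sF$ \emph{turbulent} if $f$ is isotrivial and, in local trivializations $f^{-1}(U')\cong A\times U'$ over $U$, the foliation is invariant under the translations of $A$.
\end{enumerate}
\end{definition}

The vector fields in (2) are tangent to the fibers and constant on each smooth fiber, so they commute. Hence every $\mathscr V$ of positive rank defines a foliation.

\begin{lemma}\label{lem converse}
A Kummer foliation has $\kappa(K_\sF)\leq0$. For the other three types, $K_\sF$ is not big.
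\end{lemma}

\begin{proof}
In the Kummer case, the map $\psi\colon T\dashrightarrow X$ is holomorphic outside a set of codimension two. The form $\psi^*\sigma^n$ extends to a non-zero top form on $T$, which has no zeros. So $\psi$ is a local biholomorphism wherever it is defined, and there $\psi^*K_\sF$ is trivial. By Hartogs' theorem, $H^0(X,K_\sF^{\otimes m})$ embeds into $H^0(T,\sO_T)=\C$ for every $m$.

In the other cases, the restriction of $\sF$ to a general fiber is an extension of trivial bundles. Thus $K_\sF$ is trivial on a general fiber and cannot be big.
\end{proof}

Let $\omega$ be a Ricci-flat K\"ahler form on $X$, and let $\pi$ be the orthogonal projection of $T_X$ onto a distribution $\sF$. The Chern--Weil formula for subsheaves \cite[Lemma~3.2]{Sim88} reads
\begin{equation}\label{eq chern weil}
\int_Xc_1(K_\sF)\,[\omega]^{2n-1}=c_n\int_{X\setminus\Sing\sF}|D\pi|^2\,\omega^{2n},
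\end{equation}
where $D$ is the Levi-Civita connection and $c_n>0$ depends only on $n$.

\begin{lemma}\label{lem psef}
The canonical bundle of a distribution is pseudoeffective and has non-zero first Chern class.
\end{lemma}

\begin{proof}
The holonomy group $\Sp(n)$ of a Ricci-flat K\"ahler metric on $X$ acts irreducibly, so $\pi$ is not parallel. By Yau's theorem, \eqref{eq chern weil} and~\eqref{eq fujiki}, we get $q(K_\sF,\alpha)>0$ for every K\"ahler class $\alpha$. This applies to every model, and we conclude by Theorem~\ref{thm cones}\eqref{cones dual}.
\end{proof}

\section{Ricci-flat limits and Bieberbach's theorem}\label{sec flat}

In this section, $\alpha$ is a nef class on $X$ with $q(\alpha)>0$. We fix a K\"ahler form $\omega_0$. For $\varepsilon>0$, let $\omega_\varepsilon$ be the Ricci-flat K\"ahler form in the class $\alpha+\varepsilon[\omega_0]$. We show that $X$ is bimeromorphic to a torus quotient if the limit of these metrics is flat. Flat limit metrics were used to recognize Kummer surfaces by Filip--Tosatti \cite{FT21}, in a setting where the contraction is available.

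\subsection{The limit metric}

The first of the following statements is \cite[Theorem~1.6]{CT15}. The second is a special case of the regularity theory for non-collapsed limits of Einstein manifolds \cite{CC97,CN15}, which gives the volume estimate with any exponent less than $4$.

\begin{theorem}[Collins--Tosatti; Cheeger--Colding, Cheeger--Naber]\label{thm limit}\leavevmode
\begin{enumerate}
\item There is a proper analytic subset $Z\subset X$ such that $\omega_\varepsilon$ converges, smoothly on compact subsets of $X^\circ=X\setminus Z$, to a Ricci-flat K\"ahler form $\omega_\alpha$. The metric completion $Y$ of $(X^\circ,\omega_\alpha)$ is compact and is the Gromov--Hausdorff limit of $(X,\omega_\varepsilon)$.
\item There is a closed set $S\subset Y\setminus X^\circ$ such that $Y\setminus S$ is a smooth Riemannian manifold and the $r$-neighborhood of $S$ has volume $O(r^3)$ as $r\to0$.
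\end{enumerate}
\end{theorem}

The form $\sigma$ is parallel for each $\omega_\varepsilon$, hence for $\omega_\alpha$. Moreover, Fatou's lemma gives
\begin{equation}\label{eq mass}
\int_{X^\circ}\omega_\alpha^k\wedge\omega_0^{2n-k}\leq\int_X\alpha^k\,[\omega_0]^{2n-k}<\infty\qquad(0\leq k\leq2n).
\end{equation}

\begin{lemma}\label{lem two forms}
Let $\tau$ be an $\omega_\alpha$-parallel $(2,0)$-form on a dense Zariski open subset of $X$ contained in $X^\circ$. Then $\tau\in\C\sigma$.
\end{lemma}

\begin{proof}
The form $\tau$ is holomorphic and has constant length for $\omega_\alpha$. Diagonalizing $\omega_\alpha$ with respect to $\omega_0$ at each point, we find
\[
|\tau|^2_{\omega_0}\,\omega_0^{2n}\leq C\,\omega_\alpha^2\wedge\omega_0^{2n-2}
\]
for a constant $C$. By~\eqref{eq mass}, the coefficients of $\tau$ in local coordinates on $X$ are square integrable. They therefore extend holomorphically across analytic subsets, and $\tau\in H^0(X,\Omega_X^2)$.
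\end{proof}

\subsection{Developing maps}

An incomplete flat manifold need not have an injective developing map, as a cone of real dimension two shows. The next lemma says that this cannot happen when the missing set is smaller.

\begin{lemma}\label{lem developing}
Let $R$ be a connected flat Riemannian manifold of dimension $m\geq3$ and finite volume. Let $\delta\colon R\to(0,1]$ be a $1$-Lipschitz function such that the sets $\{\delta\geq r\}$ are compact for $r>0$ and $\vol\{\delta\leq r\}=o(r^2)$ as $r\to0$. Then the developing map $\dev\colon\widetilde R\to\R^m$ of the universal cover is injective.
\end{lemma}

\begin{proof}
For $x\in R$, let $\Omega_x\subset T_xR$ be the domain of the exponential map. It is open and star-shaped, and $\exp_x$ is a local isometry on it because $R$ is flat.

\smallskip\noindent\emph{Step 1: For almost every orthonormal frame $e=(x;e_1,\dots,e_m)$, the plane spanned by $e_1,e_2$ lies in $\Omega_x$.}

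We identify this plane with $\R^2$ and write $D_s$ for its closed disc of radius $s$. Let $\mu$ be the measure on the frame bundle given by the volume of $R$ and the Haar probability measure on the fibers. For $u\in\R^2$, parallel transport along the geodesic with initial velocity $u_1e_1+u_2e_2$ is a partially defined injective map of the frame bundle. In flat charts it has the form $(x,M)\mapsto(x+Mu,M)$, so it preserves $\mu$. Hence
\begin{equation}\label{eq flow}
\mu\{e\mid u\in\Omega_x,\ \delta(\exp_xu)\leq2r\}\leq\vol\{\delta\leq2r\}.
\end{equation}

Fix $t>0$, and let $E_r$ be the set of frames with $D_t\not\subset\Omega_x$ and $\delta(x)\geq2r$. For $e\in E_r$, let $s$ be the supremum of the radii of the discs which lie in $\Omega_x$ and on which $\delta\circ\exp_x>r$. A geodesic can be continued as long as $\delta$ stays bounded away from zero. It follows that $r\leq s\leq t$, that $D_s\subset\Omega_x$, and that $\delta(\exp_xu_0)=r$ for some $u_0\in\partial D_s$. The points of $D_s$ within distance $r$ of $u_0$ contain a disc of radius $r/2$, and $\delta\circ\exp_x\leq2r$ there. Integrating~\eqref{eq flow} over $u\in D_t$ therefore gives
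\[
\frac{\pi r^2}{4}\,\mu(E_r)\leq\pi t^2\vol\{\delta\leq2r\}=o(r^2).
\]
The sets $E_r$ increase as $r$ decreases, so they all have measure zero. Since $t$ was arbitrary, Step~1 follows. The same statement then holds on $\widetilde R$.

\smallskip\noindent\emph{Step 2: The map $\dev$ is injective.}

For $x\in\widetilde R$, identify $T_x\widetilde R$ with $\R^m$ by $\dev$. The formula $s_x(\dev x+v)=\exp_xv$ defines a section $s_x$ of $\dev$ over $\dev x+\Omega_x$. Let $O\subset\widetilde R$ be an open set which $\dev$ maps isometrically onto a Euclidean ball. For $x\in O$, the section $s_x$ is inverse to $\dev|_O$ over $\dev(O)$.

By Step~1 and Fubini's theorem, almost every pair $(x,y)\in O\times O$ has the following property: $s_x$ is defined on the whole of almost every plane through $\dev x$ and $\dev y$. On such a plane, $s_x$ takes the segments starting at $\dev y$ to geodesics starting at $y$, so $s_y$ is defined there and equals $s_x$. These planes cover almost all of $\R^m$.

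Thus there is an almost everywhere defined section $s_O$ of $\dev$ such that, for almost every $x\in O$, we have $s_x=s_O$ almost everywhere. Overlapping balls give the same section. As $\widetilde R$ is connected, $s_O$ is independent of $O$ up to null sets. But $s_O$ maps almost all of $\dev(O)$ into $O$. So two disjoint balls cannot have the same image, and $\dev$ is injective.
\end{proof}

\begin{proposition}\label{prop flat}
Suppose that $\omega_\alpha$ is flat. Then there are a flat complex torus $T$, a finite group $G$ of holomorphic isometries of $T$, and a bimeromorphic map $\varphi\colon X\dashrightarrow T/G$ which restricts on $X^\circ$ to a locally isometric open embedding into the locus where $G$ acts freely.
\end{proposition}

\begin{proof}
The manifold $R=Y\setminus S$ contains $X^\circ$ as a dense open set, so it is connected and flat. By Theorem~\ref{thm limit}, we may apply Lemma~\ref{lem developing} with $\delta=\min(1,\operatorname{dist}(\cdot,S))$. Hence $\widetilde R$ is an open subset of $\R^{4n}$. The deck group acts by Euclidean motions, freely and properly discontinuously on this open set. It is therefore a discrete group of motions.

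Let $\widetilde X^\circ$ be a connected component of the preimage of $X^\circ$ in $\widetilde R$, and let $\Gamma$ be its stabilizer. The complex structure of $\widetilde X^\circ$ is parallel, so it identifies $\R^{4n}$ with $\C^{2n}$ in such a way that $\Gamma$ acts holomorphically. We obtain a holomorphic open embedding
\[
\varphi\colon X^\circ=\widetilde X^\circ/\Gamma\longrightarrow\C^{2n}/\Gamma.
\]
Its image is relatively compact because $X^\circ$ has finite diameter.

The graph of $\varphi$ has finite volume, since $\int_{X^\circ}(\omega_0+\omega_\alpha)^{2n}<\infty$ by~\eqref{eq mass}. As $\Gamma$ is discrete, the preimage of this graph is a closed analytic subset of $X^\circ\times\C^{2n}$ which has finite volume over each compact subset of $\C^{2n}$. By Bishop's extension theorem, its closure in $X\times\C^{2n}$ is analytic. Hence the closure of the graph of $\varphi$ is a compact analytic subset of $X\times(\C^{2n}/\Gamma)$, and $\varphi$ is meromorphic on $X$.

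By Remmert's theorem, the image of this closure in $\C^{2n}/\Gamma$ is compact and analytic. It has interior points, so it is the whole space. Thus $\Gamma$ is cocompact, and $\varphi$ is bimeromorphic because it is injective on $X^\circ$. By Bieberbach's theorem, the translations in $\Gamma$ form a lattice $\Lambda$ of finite index. We take $T=\C^{2n}/\Lambda$ and $G=\Gamma/\Lambda$.
\end{proof}

\section{Monodromy and the Ax--Schanuel theorem}\label{sec monodromy}

Let $f\colon X\to B$ be a non-isotrivial Lagrangian fibration. We keep the notation of Section~\ref{sec fibrations} and put $V=H^1(A_b,\C)$, with the symplectic form given by the polarization. The \emph{algebraic monodromy group} $\mathbf G$ is the identity component of the Zariski closure of the monodromy group. Let $\g\subset\mathfrak{sp}(V)$ be its complex Lie algebra.

We use the following standard consequences of the theorem of the fixed part; see \cite{Sch73,And92}. The group $\mathbf G$ is semisimple and normal in the generic Mumford--Tate group. At every point of $U$, the algebra $\g$ is stable under the circle action defining the Hodge structure and contains the endomorphisms $\theta(a)$.

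\subsection{The monodromy group}

The \emph{first prolongation} of a Lie algebra $\mathfrak h\subset\mathfrak{gl}(E)$ is the space of linear maps $t\colon E\to\mathfrak h$ with $t(v)v'=t(v')v$ for all $v,v'$. By the classification of Cartan and Kobayashi--Nagano \cite{KN65}, a complex semisimple $\mathfrak h$ which acts irreducibly and has non-zero first prolongation is $\mathfrak{sl}(E)$ or $\mathfrak{sp}(E)$.

\begin{lemma}\label{lem monodromy}
There is an orthogonal decomposition $V=V_1\oplus\dots\oplus V_k$ into complexifications of real Hodge substructures such that $\g=\bigoplus_i\mathfrak{sp}(V_i)$. The monodromy group permutes the $V_i$ transitively.
\end{lemma}

\begin{proof}
Choose $b$ with $\theta\neq0$ at $b$, and put $t(v)=\theta(\iota^{-1}(v^{1,0}))$. By Theorem~\ref{thm fibration}\eqref{fib cubic}, this is a non-zero element of the first prolongation of $\g$. Decompose $V$ into irreducible $\g$-modules $E_j$, numbered so that $t(E_1)\neq0$. For $v\in E_1$ and $v'\in E_j$ with $j\neq1$, we have
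\[
t(v)v'=t(v')v\in E_j\cap E_1=0.
\]
So $t(E_1)$ lies in the ideal $\mathfrak s\subset\g$ of elements that kill all $E_j$ with $j\neq1$. This ideal acts faithfully on $E_1$. Hence the image of $\g$ in $\mathfrak{gl}(E_1)$ has non-zero first prolongation, and is a special linear or symplectic Lie algebra. In particular it is simple, so it equals the image of $\mathfrak s$. The space $E_1=\mathfrak sV$ is orthogonal to the other $E_j$, because $\mathfrak s$ kills them. It is thus a symplectic subspace, and $\mathfrak s=\mathfrak{sp}(E_1)$.

Call a non-zero symplectic subspace $E\subset V$ a \emph{block} if $\mathfrak{sp}(E)$ is an ideal of $\g$. We have shown that a block exists. Distinct blocks are orthogonal: their ideals commute, so by Schur's lemma each acts trivially on the other block. The Hodge circle is connected, so it preserves each simple ideal of $\g$ and hence each block. The complex conjugate $\overline E$ of a block $E$ is a block. By the Riemann bilinear relations it is not orthogonal to $E$, so $\overline E=E$.

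Finally, the monodromy group permutes the blocks. The sum of the blocks in one orbit is a real invariant symplectic subspace. It defines an invariant element of $\bigwedge^2H^1(A_b,\R)$ whose rank is the dimension of this sum. By Theorem~\ref{thm fibration}\eqref{fib inv}, the sum is all of $V$.
\end{proof}

\subsection{Forms with constant periods}

On a small ball $U'\subset U$ around $b$, the local system is trivial, and the Hodge bundle defines a period map $\phi\colon U'\to\check D$. Here $\check D$ is the $\mathbf G(\C)$-orbit of $\sE_b$. By Lemma~\ref{lem monodromy}, it is the product of the Lagrangian Grassmannians of the $V_i$. We use the following special case of \cite[Theorem~1.1]{BT19}.

\begin{theorem}[Bakker--Tsimerman]\label{thm ax}
Let $\check Z\subset\check D$ be an algebraic subvariety of codimension at least $\dim U$, and let $\Delta\subset U'$ be a holomorphic disc with $\phi(\Delta)\subset\check Z$. Then $\Delta$ lies in a proper weakly special subvariety of $U$. In particular, the algebraic monodromy group of the smooth locus of the Zariski closure of $\Delta$ is a proper subgroup of $\mathbf G$.
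\end{theorem}

\begin{proposition}\label{prop periods}
Let $U^\circ\subset U$ be the complement of a proper closed analytic subset. Let $H\subset T_{U^\circ}$ and $W\subset\sE|_{U^\circ}$ be holomorphic subbundles such that $W$ is $\nabla$-parallel along every disc tangent to $H$. Then $H=0$ or $W=0$.
\end{proposition}

\begin{proof}
Suppose that both are non-zero, and take the ball $U'$ inside $U^\circ$. The map $\pi_1(U^\circ)\to\pi_1(U)$ is surjective, so loops in $U^\circ$ permute the $V_i$ transitively. The projection of $W|_{U'}$ to some $V_i$ is not identically zero. By analytic continuation, this holds for every $i$.

Let $b\in U'$ be a point where all these projections are non-zero and the Mumford--Tate group is generic. Such points are dense. Choose $w=\sum w_i\in W_b$ with $0\neq w_i\in V_i$ for all $i$. The Lagrangian subspaces of $V_i$ containing $w_i$ form a subvariety of codimension $\frac12\dim V_i$. Hence
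\[
\check Z=\{E\in\check D\mid w\in E\}
\]
has codimension $n=\dim U$.

Let $0\neq h\in H_b$. Integrating a local section of $H$, we find a disc $\Delta$ through $b$ which is tangent to $H$ and has tangent vector $h$ at $b$. By assumption $\phi(\Delta)\subset\check Z$. Theorem~\ref{thm ax} shows that the algebraic monodromy group $\mathbf G'$ of the Zariski closure of $\Delta$ is a proper subgroup of $\mathbf G$. This closure contains $b$, so it has the same generic Mumford--Tate group as $U$. By Andr\'e's theorem \cite{And92}, $\mathbf G'$ is normal in that group, hence in $\mathbf G$. Therefore $\mathbf G'$ acts trivially on some $V_i$. By the theorem of the fixed part, the Hodge structure of this $V_i$ is constant along $\Delta$, so $\theta(h)|_{V_i}=0$.

A complex vector space is not a finite union of proper subspaces. So there is one index $i$ with $\theta(H_b)|_{V_i}=0$. For fixed $i$, this is a closed analytic condition on $b\in U'$, and the union of these $k$ conditions holds on a dense set. Hence one of them holds on all of $U'$. By analytic continuation and transitivity, they all do. Thus $\theta(H)=0$, which contradicts Theorem~\ref{thm fibration}\eqref{fib var}.
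\end{proof}

\section{Classification of foliations on hyperk\"ahler manifolds}\label{sec classification}

We can now state the result which contains Theorems~\ref{thm intro} and~\ref{thm intro projective}.

\begin{theorem}\label{thm main}
Let $\sF$ be a foliation on an irreducible symplectic manifold $X$ of dimension $2n$. Then $\kappa(K_\sF)\in\{0,n,2n\}$, and the following hold:
\begin{enumerate}
\item\label{main zero} We have $\kappa(K_\sF)=0$ if and only if $\sF$ is a Kummer foliation.
\item\label{main n} If $\kappa(K_\sF)=n$, then $\sF$ is vertical linear, a pullback, or turbulent with respect to a Lagrangian fibration on a model of $X$. Conversely, foliations of these types have $\kappa(K_\sF)\leq n$.
\item\label{main nonproj} If $X$ is not projective, then $\kappa(K_\sF)\leq n$, and the fibration in~\eqref{main n} exists on $X$ itself.
\end{enumerate}
\end{theorem}

The proof rests on two propositions, one for each way in which $K_\sF$ can fail to be big. The first does not use integrability. Its first step, passing to the limit in the Chern--Weil formula, is the method used by Guenancia \cite{Gue16} to prove the polystability of tangent sheaves.

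\begin{proposition}\label{prop kummer}
Let $\sF$ be a distribution on $X$, and let $\alpha$ be a nef class with $q(\alpha)>0$ and $q(K_\sF,\alpha)=0$. Then $\omega_\alpha$ is flat, $\sF$ is $\omega_\alpha$-parallel and Lagrangian, and $\sF$ is a Kummer foliation.
\end{proposition}

\begin{proof}
Apply~\eqref{eq chern weil} to $\omega_\varepsilon$. By~\eqref{eq fujiki}, the left-hand side tends to zero with $\varepsilon$. On $X'=X^\circ\setminus\Sing\sF$, the metrics and the projections converge smoothly on compact sets. Hence the $\omega_\alpha$-orthogonal projection $\pi$ onto $\sF$ is parallel. We obtain a parallel splitting $T_{X'}=\sF\oplus\sF'$.

The form $\sigma(\pi\,\cdot,\pi\,\cdot)$ is parallel, so it is a multiple of $\sigma$ by Lemma~\ref{lem two forms}. It is degenerate, so it vanishes. The same argument applies to $1-\pi$. Thus $\sF$ and $\sF'$ are both isotropic, and therefore both Lagrangian.

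Let $\Theta$ be the curvature tensor of $\omega_\alpha$, and let $\xi,\eta,\zeta$ be vectors of type $(1,0)$ at a point of $X'$. The endomorphism $\Theta(\xi,\bar\eta)$ preserves the splitting and is skew with respect to $\sigma$. If $\xi\in\sF$ and $\zeta\in\sF'$, the K\"ahler symmetry gives
\[
\Theta(\xi,\bar\eta)\zeta=\Theta(\zeta,\bar\eta)\xi\in\sF'\cap\sF=0.
\]
So $\Theta(\xi,\bar\eta)$ vanishes on $\sF'$. As $\sigma$ pairs $\sF$ perfectly with $\sF'$, it vanishes on $\sF$ as well. Exchanging $\sF$ and $\sF'$, we get $\Theta=0$ on $X'$, and by continuity on $X^\circ$.

Now apply Proposition~\ref{prop flat}. The preimage of $\varphi(X')$ in $T$ is connected, since it is open and contains a dense Zariski open set. The pullbacks of $\sigma$ and $\sF$ to this preimage are parallel and $G$-invariant. They are therefore a constant symplectic form and a linear Lagrangian foliation, both preserved by $G$.
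\end{proof}

\begin{proposition}\label{prop fibered}
Let $f\colon X\to B$ be a Lagrangian fibration, and let $\ell$ be the pullback of an ample class. A foliation $\sF$ with $q(K_\sF,\ell)=0$ is vertical linear, a pullback, or turbulent.
\end{proposition}

\begin{proof}
\emph{Step 1: The vertical and horizontal parts of $\sF$ are constant along the general fiber.}

On $X_U=f^{-1}(U)$, put $\sF_v=\sF\cap T_{X_U/U}$ and $\sF_h=\sF/\sF_v$, and let $r_v,r_h$ be their ranks. There is an analytic set $\Sigma\subset X_U$ of codimension at least two outside which $\sF_v$ and $\sF$ are subbundles of $T_X$. The inclusion and $df$ induce non-zero maps
\begin{equation}\label{eq plucker}
\det\sF_v\longrightarrow\textstyle\bigwedge^{r_v}T_{X_U/U},\qquad
\det\sF_h\longrightarrow\bigwedge^{r_h}f^*T_U.
\end{equation}
Let $U^\circ\subset U$ be the set of $b$ such that $\Sigma\cap A_b$ has codimension at least two in $A_b$ and neither map vanishes identically on $A_b$. Its complement is a proper closed analytic subset.

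Fix $b\in U^\circ$, and compute degrees on $A_b$ with a K\"ahler class of $X$. Both targets in~\eqref{eq plucker} are trivial on $A_b$, so both line bundles have non-positive degree there. The sum of the two degrees is $-\deg K_\sF|_{A_b}$, which is zero by~\eqref{eq fujiki}. A line bundle of degree zero with a non-zero map to $\sO_{A_b}$ is trivial. So on $A_b$ the maps~\eqref{eq plucker} are given by constant non-zero vectors.

Consequently, there are subspaces $L_b\subset H^0(A_b,T_{A_b})$ and $H_b\subset T_bU$ with
\[
\sF_x\cap T_xA_b=L_b,\qquad df(\sF_x)=H_b\qquad\text{for all }x\in A_b\setminus\Sigma.
\]
Using local sections of $f$ which avoid $\Sigma$, we see that they form holomorphic subbundles $L$ and $H$ over $U^\circ$. Let $W\subset\sE|_{U^\circ}$ be the annihilator of $L$.

If $H=0$, then $\sF$ is vertical linear. Indeed, we can take for $\mathscr V$ the kernel of the map $\Omega^1_B\to f_*(T_X/\sF)$ induced by $\sigma$. If $W=0$ and $H\neq0$, then $\sF=df^{-1}(H)$ over $U^\circ$. Here $H$ is involutive because $\sF$ is, and it extends to $B$ as the annihilator of the kernel of $\Omega^1_B\to f_*(\sF^\vee)$. So $\sF$ is a pullback.

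\smallskip\noindent\emph{Step 2: If $f$ is isotrivial, then $\sF$ is turbulent.}

Choose a trivialization $f^{-1}(U')\cong A\times U'$, and let $b\in U'\cap U^\circ$. For $x\in A_b\setminus\Sigma$, the space $\sF_x/L_b$ is the graph of a linear map $H_b\to H^0(A,T_A)/L_b$. This map depends holomorphically on $x$. By Hartogs' theorem and the compactness of $A$, it is independent of $x$. Hence $\sF$ is invariant under translations.

\smallskip\noindent\emph{Step 3: If $f$ is not isotrivial, then $H=0$ or $W=0$.}

We check the hypothesis of Proposition~\ref{prop periods}. Let $\Delta\subset U^\circ$ be a disc tangent to $H$, with coordinate $z$, and put $M=f^{-1}(\Delta)$. On $M\setminus\Sigma$, the intersection $\sF_M=\sF\cap T_M$ is an involutive subbundle of $T_M$. It surjects onto $f^*T_\Delta$ with kernel $f^*L$.

Let $w$ be a holomorphic section of $W|_\Delta$. There is a unique holomorphic $1$-form $\widetilde w$ on $M\setminus\Sigma$ which vanishes on $\sF_M$ and restricts to $w$ on the fibers. It extends to $M$ by Hartogs' theorem. Holomorphic $1$-forms on a torus are closed, so $d\widetilde w$ vanishes on the fibers. Thus $d\widetilde w=dz\wedge w'$ for a holomorphic section $w'$ of $\sE|_\Delta$. For a locally constant family of $1$-cycles $\gamma_z$ in the fibers, Stokes' theorem gives
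\[
\frac{d}{dz}\int_{\gamma_z}w=\int_{\gamma_z}w',
\]
that is, $\nabla_{\partial/\partial z}w=w'$.

Let $\xi$ be a local section of $\sF_M$ lifting $\partial/\partial z$, and let $\xi'$ be a local section of $f^*L$. Since $\sF_M$ is involutive,
\[
w'(\xi')=d\widetilde w(\xi,\xi')=-\widetilde w([\xi,\xi'])=0.
\]
So $w'$ is a section of $W$. Hence $W$ is parallel along $\Delta$, and Proposition~\ref{prop periods} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm main}]
By Lemma~\ref{lem psef} and Theorem~\ref{thm cones}\eqref{cones zariski}, we can write $K_\sF=P+N$ with $\kappa(K_\sF)=\kappa(P)$. If $q(P)>0$, then $X$ is projective and $P$ is big, so $\kappa(K_\sF)=2n$.

Suppose that $P\neq0$ and $q(P)=0$. Lemma~\ref{lem syz} gives $\kappa(K_\sF)=n$ and a Lagrangian fibration on a model, which is $X$ itself if $X$ is not projective. As $q(K_\sF,P)=q(P)+q(N,P)=0$, Proposition~\ref{prop fibered} applies to this fibration.

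Suppose finally that $P=0$. Then $\kappa(K_\sF)=0$, and $N\neq0$ by Lemma~\ref{lem psef}. Let $E_1,\dots,E_s$ be the components of $N$. To see that $\sF$ is a Kummer foliation, it suffices by Proposition~\ref{prop kummer} to find a class $\alpha$ which is nef on a model, has $q(\alpha)>0$, and is orthogonal to all $E_j$.

If $\NS(X)$ is negative definite, any class in the positive cone which is orthogonal to $\NS(X)$ will do, by Lemma~\ref{lem model}. Otherwise, take a K\"ahler class $\beta$, chosen to be rational if $X$ is projective. There are unique numbers $a_j$ such that $\alpha=\beta+\sum a_jE_j$ is orthogonal to all $E_j$. The Gram matrix of the $E_j$ is negative definite with non-negative off-diagonal entries, and $q(\beta,E_j)>0$, so all $a_j$ are non-negative. It follows that $q(\alpha)=q(\alpha,\beta)>0$ and that $q(\alpha,D)\geq0$ for every prime divisor $D$. Hence $\alpha\in\BK$.

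If $X$ is projective, Lemma~\ref{lem model}\eqref{model proj} applies to $\alpha$. If it is not, then $\NS(X)$ is degenerate and contains the negative class $E_1$. It thus spans a proper subspace of $H^{1,1}(X,\R)$ of dimension at least two. So $b_2(X)\geq5$, and Lemma~\ref{lem model}\eqref{model big} applies.

The three cases show that $\kappa(K_\sF)\in\{0,n,2n\}$ and prove~\eqref{main nonproj} and the direct implications in~\eqref{main zero} and~\eqref{main n}. The converse implications now follow from Lemma~\ref{lem converse}.
\end{proof}

\section{Applications and examples}\label{sec examples}

When $X$ has no non-constant meromorphic functions, the classification becomes a count.

\begin{corollary}\label{cor count}
Let $X$ be an irreducible symplectic manifold of algebraic dimension zero. Then every distribution on $X$ is a Lagrangian foliation. The set of distributions is empty, has exactly two elements, or is parametrized by $\P^1$. It is empty if $b_2(X)-\rho(X)\geq7$.
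\end{corollary}

\begin{proof}
The lattice $\NS(X)$ is negative definite. Indeed, it is negative semidefinite, and a non-zero isotropic class would be nef up to sign by Lemma~\ref{lem model}, hence give a Lagrangian fibration by Lemma~\ref{lem syz}. Choose $\alpha$ in the positive cone orthogonal to $\NS(X)$. Then Proposition~\ref{prop kummer} applies to every distribution with this one class $\alpha$.

Suppose that a distribution exists. Let $T/G$ be given by Proposition~\ref{prop flat}, and let $E$ be the representation of $G$ on the constant vector fields of $T$. The distributions on $X$ correspond to the non-zero proper subrepresentations of $E$. These are all Lagrangian, hence irreducible. So $E$ is the sum of two irreducible representations. If they are not isomorphic, they are the only two such subrepresentations. Otherwise, the subrepresentations form a projective line.

Accordingly, $H^{1,1}(T)^G\cong\operatorname{End}_G(E)$ has dimension $2$ or $4$. By Lemma~\ref{lem two forms}, $H^{2,0}(T)^G$ has dimension one. Thus $\dim H^2(T,\Q)^G\leq6$. The smallest subspace of $H^2(X,\Q)$ whose complexification contains $\sigma$ has dimension $b_2(X)-\rho(X)$. Pulling back to a K\"ahler resolution of $T\dashrightarrow X$ identifies it with a subspace of $H^2(T,\Q)^G$. Hence $b_2(X)-\rho(X)\leq6$.
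\end{proof}

In particular, if $n\geq2$, such a manifold has no foliation by curves and no foliation of codimension one. The next two examples show that both non-empty cases occur in every dimension and that the bound is sharp.

\begin{example}
Let $A$ be a two-dimensional torus with $\NS(A)=0$, and let $n\geq2$. The generalized Kummer manifold $K_n(A)$ has algebraic dimension zero and $b_2-\rho=7-1=6$. Each line in the tangent space of $A$ gives a linear foliation on the kernel of the sum map $A^{n+1}\to A$, and this foliation is invariant under permutations. By Corollary~\ref{cor count}, the resulting pencil contains all foliations on $K_n(A)$. For $n=1$, the same holds for the Kummer surface of $A$.
\end{example}

\begin{example}\label{ex order three}
Let $A$ be a very general two-dimensional torus with a symplectic automorphism of order three fixing the origin. Let $S$ be the K3 surface obtained by resolving $A/(\Z/3)$. The Douady space $S^{[n]}$ has algebraic dimension zero and is bimeromorphic to $A^n/G$ with $G=(\Z/3)^n\rtimes\mathfrak S_n$. The two eigendirections of the automorphism give two non-isomorphic irreducible representations of $G$. So $S^{[n]}$ has exactly two foliations. Here $A^n/G$ has second Betti number $4$, which is outside the range of \cite{BL21}.
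\end{example}

\begin{example}
Let $X$ be non-projective with a non-isotrivial Lagrangian fibration $f\colon X\to B$. The pullback of an ample class is isotropic, hence orthogonal to all of $\NS(X)$. By the proof of Proposition~\ref{prop fibered}, every foliation on $X$ is vertical linear or a pullback. Foliations of rank less than $n$ are thus tangent to $f$, those of rank greater than $n$ come from $B$, and $f$ itself defines the only foliation of rank $n$.

This fails for isotrivial fibrations. Let $E_1,E_2$ be elliptic curves with coordinates $z_1,z_2$, and let $u$ be an even meromorphic function on $E_2$. The form $dz_1-u(z_2)\,dz_2$ defines a foliation on the Kummer surface $S$ of $E_1\times E_2$. Its $n$-fold product descends to a foliation of rank $n$ on $S^{[n]}$. This foliation is turbulent for the fibration $S^{[n]}\to\P^n$ induced by $S\to E_2/\pm1$, and it is transverse to the general fiber.
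\end{example}

\end{document}
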